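# Where the Johnson radius is the limit for Reed–Solomon codes, and where it is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** The algorithms of Guruswami–Sudan and Wu decode every Reed–Solomon code up to the Johnson radius. We show that this is optimal, even if one only has to decide whether a nearby codeword exists. Under the randomized Exponential Time Hypothesis, correcting $n^{1/2+\eta}$ further errors takes time $n^{\Omega(\log n)}$. This holds for full-length codes of limiting rate $Q^{-2}$ or $(1-1/Q)^2$, for every prime power $Q$. Earlier hardness results were all within $o(n)$ of capacity.

We also show that the Johnson radius is not the limit at every rate. For example, at every rate in $(4/9,\,121/256)$, every Reed–Solomon code over every field has constant list size beyond the Johnson radius. This answers a question of Alrabiah, Goyal and Guruswami.

## 1. Introduction

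A Reed–Solomon code of length $n$ and degree $k$ consists of the evaluations of all polynomials of degree at most $k$ at $n$ distinct field elements. It is *full-length* if these elements form the whole field. *Bounded distance decoding* (BDD) asks whether some codeword agrees with a given word in at least $\tau$ positions.

Guruswami and Sudan [GS] find all such codewords in polynomial time when $\tau>\sqrt{kn}$, the Johnson bound. Wu [Wu] reaches the same bound by rational curve fitting. Capacity corresponds to $\tau\approx k$. We study what happens in between.

### Previous results

**Hardness.** BDD was known to be NP-hard when $\tau-k$ is:

- a constant (Guruswami–Vardy [GV]);
- of order $\log n/\log\log n$ (Gandikota–Ghazi–Grigorescu [GGG]);
- $n^{c}$ with $c<1/2$ (Wan–Zhang [WZ]).

These reductions use specially chosen evaluation points in fields of superpolynomial size. For full-length codes, Cheng and Wan [CW] gave reductions from discrete logarithms, again with $\tau-k=o(n)$. Wan and Zhang name two remaining challenges: full-length codes, and $\tau-k=\Omega(n)$ at constant rate.

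**Large characteristic.** Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] and Jeronimo [J] decode up to capacity over prime fields, with polynomial list size. Slightly beyond the Johnson radius, Gabizon obtains linear list size in sufficiently large characteristic (see [CWYZ]). Constant list size was known for random or specially constructed evaluation points (see [AGG]).

**Fixed characteristic.** Alrabiah, Goyal and Guruswami [AGG] found lists of size $n^{\Omega(\log n)}$ just beyond the Johnson radius at the rates $Q^{-2}$ and $(1-1/Q)^2$. Zhu [Z] and Dao–Kominers–Thaler–Zheng (see [AGG]) independently found such lists in characteristic 2. It is left open in [AGG] whether this happens at every rate. Large lists prevent enumeration, but they do not imply that finding one codeword is hard.

### New results

**Theorem 1.** Fix a prime power $Q$, a value $\alpha\in\{1/Q,\,1-1/Q\}$, and $\eta>0$. There is a randomized polynomial-time reduction from a graph on $N$ vertices and an integer $\kappa\le\log_2N$ to a BDD instance for a full-length code over $\mathbb F_n$, where $n=Q^m\le N^{O(1)}$ and
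$$k=(\alpha^2-o(1))n,\qquad \tau\ge\sqrt{kn}-n^{1/2+\eta}.$$
With probability $1-o(1)$, the instance has a solution if and only if the graph has a $\kappa$-clique.

**Corollary 2.** These instances have no randomized polynomial-time algorithm unless Clique has a randomized fixed-parameter algorithm. Under the randomized Exponential Time Hypothesis, they have no algorithm running in time $n^{c\log n}$, for some $c>0$.

The same holds at every limiting rate $R\in(0,1)$ for relative radius $\max\{1-2R,\ \tfrac23(1-R)\}+o(1)$, with suitable evaluation points in binary fields of size $2^{O(n)}$.

For the second theorem, let $0<\alpha<1$ and $\beta=1-\alpha$. Call a characteristic $p\ge0$ *good for $\alpha$* if at least one of the following holds.

- **(a)** $\alpha\ne1/2$, and either $p=0$ or $\min(\alpha,\beta)>\big(1+(p+1)^{-1/2}\big)/p$.
- **(b)** $\alpha>5/8$, and no positive multiple $t$ of $p$ satisfies $1/t\le\beta\le1/t+1/t^2$.

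**Theorem 3.** For each $\alpha$ there are $\delta>0$ and $L<\infty$ with the following property. Over any field of good characteristic, for any $n$ evaluation points and any received word, at most $L$ polynomials of degree at most $(\alpha^2+\delta)n$ have agreement at least $(\alpha-\delta)n$.

Thus every Reed–Solomon code has constant list size beyond the Johnson radius in each of these cases:

| Fields | Rates |
|---|---|
| all fields | $(4/9,\,121/256)$ and infinitely many other intervals |
| characteristic 2 | also $(25/64,\,4/9]$, $(9/16,\,841/1296)$, … |
| characteristic $\ne2$ | $1/2$ |
| characteristic 0, or large in terms of the rate | every rate except $1/4$ |

As far as I know, no polynomial list bound at a constant distance beyond the Johnson radius was known for arbitrary evaluation points in any fixed characteristic. The threshold in (a) cannot be lowered below $1/p$, by [AGG].

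**Limitations.** Theorem 1 meets both challenges of [WZ] under the hypotheses of Corollary 2, but it does not prove NP-hardness. Theorem 3 is combinatorial, and we do not compute $\delta$.

Sections 2 and 3 are independent.

## 2. Hardness at the Johnson radius

We start from the received word $X^{\alpha n}$. Its known nearby codewords have quadrics, or their complements, as agreement sets. We prove that *all* nearby codewords do. We then show that on a small random subspace the nearest codewords realize any prescribed quadric, and we encode Clique on that subspace. Combining a dense ball with a random linear map follows the approach of Ajtai, Micciancio and [DMS].

### 2.1 Notation

Let $p$ be the characteristic of $\mathbb F_Q$. Let $m$ be large and even, and let $1\le d\le m/20$. Put
$$n=Q^m,\quad \mathbb F=\mathbb F_n,\quad h=\tfrac m2-d,\quad a=Q^{m-h-1},\quad k_0=\frac n{Q^2}-\frac{(Q-1)a}{Q}.$$
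Write $\Lambda=X^n-X$, $\ Y=X^{n/Q}$ and $\Lambda_S=\prod_{s\in S}(X-s)$. We treat the two values of $\alpha$ together.

| Case | $\alpha$ | $k_*$ | $\tau_*$ | $E(T)$ | $c_*$ |
|---|---|---|---|---|---|
| low | $1/Q$ | $k_0$ | $n/Q-(Q-1)a$ | $\{T=0\}$ | $0$ |
| high | $1-1/Q$ | $n-2n/Q+k_0$ | $n-n/Q-a$ | $\{T\ne0\}$ | $1$ |

Let $\operatorname{Agr}(f)=\{x\in\mathbb F:f(x)=x^{\alpha n}\}$.

A *quadratic function* on an $\mathbb F_Q$-space is a polynomial over $\mathbb F_Q$ of degree at most 2 in the coordinates. A *quadratic form* $T$ is one that is homogeneous of degree 2. Its *rank* is the rank of $B_T(x,y)=T(x+y)-T(x)-T(y)$.

For a rational function, $\deg$ is the numerator degree minus the denominator degree. Its *height* is the larger of the two, in lowest terms.

### 2.2 Many nearby codewords

The next lemma is the construction of [AGG], with $d$ left as a parameter.

**Lemma 4.** There is a set $\mathcal T$ of at least $Q^{dm/4}$ quadratic forms on $\mathbb F$ such that:

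1. every nontrivial $\mathbb F_Q$-combination of two distinct members has rank at least $m-2d$;
2. for each $T\in\mathcal T$, some $f$ of degree at most $k_*$ has $\operatorname{Agr}(f)=E(T-c_*)$, and this set has size $\tau_*$.

*Proof.* Let $\mathcal V$ be the space of polynomials that map $\mathbb F$ into $\mathbb F_Q$ and use only monomials $X^{Q^i+Q^j}$, where $0\le i,j<m$ are at cyclic distance at least $h$ modulo $m$.

Take $0\ne T\in\mathcal V$. Its terms involving the index $m-1$ sum to $AY$, where $A=\sum_{j=h-1}^{m-h-1}c_jX^{Q^j}$. The polynomial $T^Q-A^Q\Lambda$ has degree below $n$ and agrees with $T$ on $\mathbb F$. Therefore
$$T^Q-T=A^Q\Lambda,\qquad T'=A^Q. \tag{1}$$
In particular $A\ne0$. Since $A$ is a $Q^{h-1}$-th power, it has at most $Q^{2d}$ distinct roots.

If $w$ lies in the radical of $B_T$, then $T(X+w)-T(X)-T(w)$ is the zero polynomial. Its coefficient of $X$ is $A(w)^Q$, so $A(w)=0$. Hence $T$ has rank at least $m-2d$.

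*The forms.* The form $\Psi(x)=\operatorname{Tr}_{\mathbb F_{\sqrt n}/\mathbb F_Q}(x^{1+\sqrt n})$ has rank $m$, so it vanishes on a subspace of dimension $m/2-1$. Let $J$ be any $d$-dimensional subspace of that subspace. There are at least $Q^{d(m/2-1-d)}$ choices.

Let $J^\perp$ be its orthogonal space under $B_\Psi$. Put $M=\Lambda_{J^\perp}$ and $P=\Lambda_{M(\mathbb F)}$. These are $Q$-linearized polynomials with $P\circ M=\Lambda$. Since $\Lambda$ commutes with $M$, also $M\circ P=\Lambda$. Thus $\deg P=Q^d$ and $P(\mathbb F)=J^\perp$.

Let $T=\Psi\circ P$, reduced modulo $\Lambda$. Then $T\in\mathcal V$, and $T\neq0$ because $\dim J^\perp>m/2$. The space $W=P^{-1}(J)\subseteq\mathbb F$ has $Q^{2d}$ elements and lies in the radical, and $T$ vanishes on it. So $W$ is the whole root set of $A$. It follows that $\deg A=a$ and $\deg T=n/Q+a$.

The subspace $\ker P\subseteq W$ determines $J$, so each $W$ arises from at most $Q^{2d^2}$ choices of $J$. Keep one form for each $W$. This leaves at least $Q^{dm/4}$ pairwise non-proportional forms, and proves (1) of the lemma.

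*The codewords.* For $c\in\mathbb F_Q^*$, the polynomial $T-c$ is coprime to $A$. By equation (1), $T-c$ divides $\Lambda$ and $A^Q$ divides $T$. So $T$ takes each nonzero value exactly $n/Q+a$ times, which gives $|E(T-c_*)|=\tau_*$.

The polynomial $T/A$ has zero set $\{T=0\}$ in $\mathbb F$, and $(T/A-Y)^Q=T/A^Q-X$. Hence $\deg(T/A-Y)\le k_0$. In the low case take $f=Y-T/A$.

The polynomial $\Lambda A/(T-1)$ has zero set $\{T\ne1\}$ in $\mathbb F$. Since $(T-1)/A-Y$ has degree at most $k_0$, this polynomial equals $X^{n-n/Q}-f$ with $\deg f\le n-2n/Q+k_0$. This settles the high case. ∎

### 2.3 All nearby codewords come from quadrics

Put $\Delta=n^{0.6}$.

**Lemma 5.** Let $\Phi=\Lambda_Su/v$, where $S\subseteq\mathbb F$ and $u,v\in\mathbb F[X]$ are nonzero of degree at most $\Delta$. Suppose $g=\Phi-Y$ has degree at most $n/Q^2$. Then the zeros of $\Phi$ in $\mathbb F$ form the zero set of a quadratic function.

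*Proof.* Put
$$D=\Phi^Q-\Lambda=X+g^Q,\qquad \rho=\Phi/D.$$
Note that $D'=1$. The polynomial $v^QD$ is divisible by $\Lambda_S$ and has degree at most $n/Q+Q\Delta$. Also $|S|=n/Q+O(\Delta)$. Hence $\rho$ has height $O(\Delta)$, and $\deg D=n/Q-O(\Delta)$.

*Step 1: $\rho$ is a high power.* We use the following observation.

> Suppose $\rho$ has height at most $b$ and $\rho=\theta^{p^j}(1+\epsilon)$, where $\theta,\epsilon\in\mathbb F(X)$ and $\deg\epsilon<-2b$. Then $\rho$ is a $p^j$-th power.

Indeed, for $j\ge1$ the function $\rho'/\rho=\epsilon'/(1+\epsilon)$ has degree below $-2b$, but its denominator has degree at most $2b$. So it is zero, and $\rho$ is a $p$-th power. Take $p$-th roots and repeat with $b/p$.

Now suppose $\rho$ is a $Q^s$-th power, where $1\le Q^s\le n^{0.3}$. Iterate the identity $D=X-X^n+\rho^QD^Q$ a total of $s+1$ times. This gives
$$D=D_0+e,\qquad e=X+\sum_{i=1}^{s}\rho^{Q+\dots+Q^i}X^{Q^i},$$
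where $D_0$ is a $Q^{s+1}$-th power and $\deg e=O(n^{0.9})$. Therefore
$$\rho=\frac Y{D_0}\cdot\frac{1+g/Y}{1+e/D_0}=\frac Y{D_0}(1+\epsilon),\qquad\deg\epsilon\le-\frac n{3Q}.$$
By the observation, $\rho$ is a $Q^{s+1}$-th power. By induction, $\rho$ is a $Q^s$-th power for some $Q^s>n^{0.3}$.

*Step 2: $\rho$ is a polynomial.* At a finite pole of $\Phi$, the function $D$ has a pole of higher order, so $\rho$ vanishes. Elsewhere, a finite pole of $\rho$ is a zero of $D$, and is simple because $D'=1$. A $p$-th power has no simple poles. Thus $\rho$ is a polynomial, with $O(n^{0.3})$ distinct roots.

*Step 3: $\rho=A^{Q-1}$ for some $A\in\mathbb F[X]$.* This is trivial for $Q=2$. For $Q\ge3$, let $\chi$ be a character of $\mathbb F^*$ of order $Q-1$. For all but $O(\Delta)$ points $x\in\mathbb F\setminus S$ we have $\rho(x)=\Phi(x)^{1-Q}$, and so $\chi(\rho(x))=1$. Consequently
$$\Big|\sum_{x\in\mathbb F}\chi(\rho(x))\Big|\ge n/3-O(\Delta).$$
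Weil's theorem [LN, Theorem 5.41] bounds this sum by $\sqrt n$ times the number of distinct roots, unless $\rho=cA^{Q-1}$. That bound is $O(n^{0.8})$, so $\rho$ has this form. Moreover $\chi(c)=1$, so $c$ can be absorbed into $A$.

*Step 4: the quadric.* Put $T=A\Phi$. Then
$$T^Q-T=A^Q(\Phi^Q-D)=A^Q\Lambda.$$
So $T$ is a polynomial of degree $n/Q+O(\Delta)$ that maps $\mathbb F$ into $\mathbb F_Q$. At a zero $x\in\mathbb F$ of $T$ we have $\operatorname{ord}_xT=1+Q\operatorname{ord}_xA$. Hence $T$ and $\Phi=T/A$ have the same zeros in $\mathbb F$.

Since $T^Q\equiv T\pmod\Lambda$, the exponents of $T$ are closed under cyclic shifts of their $m$ base-$Q$ digits. Shift any nonzero digit to the top position. The degree bound forces it to equal 1 and to be followed by at least $0.4m-O(1)>m/3$ zeros. So each exponent has digit sum at most 2. The maps $x\mapsto x^{Q^i}$ are $\mathbb F_Q$-linear, so $T$ is a quadratic function. ∎

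**Lemma 6.** If $\deg f\le k_*$ and $|\operatorname{Agr}(f)|\ge\alpha n-\Delta$, then $|\operatorname{Agr}(f)|\le\tau_*$ and $\operatorname{Agr}(f)=E(T)$ for a quadratic function $T$. There are at most $Q^{(m+1)^2}$ such $f$.

*Proof.* In the low case, apply Lemma 5 to $\Phi=Y-f$ and $S=\operatorname{Agr}(f)$. Every point of $S$ is a root of $X-f^Q\ne0$, so $|S|\le Qk_0=\tau_*$.

In the high case, write $X^{n-n/Q}-f=\Lambda_{\operatorname{Agr}(f)}\,v$ and put $S=\mathbb F\setminus\operatorname{Agr}(f)$. Then $\deg v\le\Delta$, and $v$ has no root in $S$. The function
$$\Phi=\Lambda/(X^{n-n/Q}-f)=\Lambda_S/v$$
has zero set $S$, and $g=\Phi-Y$ has degree at most $k_0$. So Lemma 5 applies. The nonzero polynomial $v^Q(X+g^Q)$ vanishes on $S$, whence
$$n/Q+\deg v=|S|\le Q\deg v+Qk_0.$$
This gives $\deg v\ge a$, that is, $|\operatorname{Agr}(f)|\le\tau_*$.

Finally, $\operatorname{Agr}(f)$ has more than $k_*$ points, so it determines $f$. There are at most $Q^{(m+1)^2}$ quadratic functions. ∎

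### 2.4 Realizing a prescribed form

**Lemma 7.** Fix a quadratic form $\pi$ on $\mathbb F_Q^d$, and let $\varphi:\mathbb F_Q^d\to\mathbb F$ be a uniformly random linear map. With probability $1-o(1)$, some $T\in\mathcal T$ satisfies $T\circ\varphi=\pi$.

*Proof.* Let $x_1,\dots,x_d$ be the images of the standard basis. The condition $T\circ\varphi=\pi$ prescribes the $\nu=d(d+1)/2$ values $T(x_i)$ and $B_T(x_j,x_i)$, $j<i$. Reveal the $x_i$ in order.

Fix distinct $T_1,T_2\in\mathcal T$. On an affine subspace of codimension at most $2d$, the quadratic part of each nontrivial combination has rank at least $m-6d\ge m/2$. A quadratic function whose quadratic part has rank $r$ has additive character averages of absolute value at most $Q^{-r/2}$. So on such a subspace, $(T_1,T_2)$ takes each value with probability $Q^{-2}(1+O(n^{-1/4}))$.

Call step $i$ *bad* if the functionals $B_{T_1}(x_i,\cdot)$ and $B_{T_2}(x_i,\cdot)$ are linearly dependent modulo those from earlier steps. By the rank bound in Lemma 4, this has conditional probability at most $Q^{2+4d-m}$.

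Fix the set of bad steps, say of size $b$. At each other step, impose only the two quadratic conditions and the linear conditions from earlier steps that are not bad. Those linear conditions are independent. In total we impose $(d-b)(d-b+1)\ge2\nu-2db$ conditions. Summing over the possible sets of bad steps gives
$$\Pr[T_1\circ\varphi=T_2\circ\varphi=\pi]\le(1+o(1))\,Q^{-2\nu}\,(1+Q^{2+6d-m})^d=(1+o(1))\,Q^{-2\nu}.$$

For a single form $T$, count only the sequences in which the functionals $B_T(x_i,\cdot)$ stay independent. This gives
$$\Pr[T\circ\varphi=\pi]\ge\prod_{i=1}^d\Big(Q^{-i}\big(1-O(n^{-1/4})\big)-Q^{3d-m}\Big)=(1-o(1))\,Q^{-\nu}.$$
Since $|\mathcal T|Q^{-\nu}\to\infty$, Chebyshev's inequality finishes the proof. ∎

### 2.5 Encoding Clique

We may assume that $\kappa\ge2$ and that the graph has an edge.

**Lemma 8.** In either case, one can compute in polynomial time a dimension $r=O(\log N)$, disjoint sets $U,V\subseteq\mathbb F_Q^r$, and an integer $0\le\theta\le Q^r$ with these properties.

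- If there is a $\kappa$-clique, some quadratic function $\pi$ has $U\subseteq E(\pi)$ and $|V\cap E(\pi)|=\theta$.
- Otherwise, every quadratic function $\pi$ with $U\subseteq E(\pi)$ has $|V\cap E(\pi)|\ge\theta+N$.

*Proof.* Identify the vertices with distinct elements of $\mathbb F_{Q^e}$, where $N\le Q^e<QN$. Let $\ell=\kappa+4e$. For $i\le\kappa$ and a vertex $x$, put
$$s_{i,x}=(\mathbf e_i;\,1,x,x^2,x^3)\in\mathbb F_Q^{\ell}.$$
The *tests* are the vectors $u=\mathbf e_i$ and $u=\mathbf e_i+\mathbf e_j$ $(i<j)$ in $\mathbb F_Q^\kappa$. Their sets of allowed answers are
$$S_{\mathbf e_i}=\{s_{i,x}:x\text{ a vertex}\},\qquad S_{\mathbf e_i+\mathbf e_j}=\{s_{i,x}+s_{j,y}:xy\text{ an edge}\}.$$
Every vector in $S_u$ begins with $u$, so no two are proportional. A linear map $M:\mathbb F_Q^\kappa\to\mathbb F_Q^\ell$ *passes* $u$ if $Mu$ is a nonzero multiple of a vector in $S_u$.

A clique $x_1,\dots,x_\kappa$ gives a map $M\mathbf e_i=s_{i,x_i}$ that passes all tests. Conversely, suppose $M$ passes all tests. Write $M\mathbf e_i=\lambda_is_{i,x_i}$ and $M(\mathbf e_i+\mathbf e_j)=\lambda(s_{i,x}+s_{j,y})$. The first block gives $\lambda_i=\lambda_j=\lambda$. Vandermonde independence then gives $\{x_i,x_j\}=\{x,y\}$. So the $x_i$ form a clique.

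Put $c=(Q-1)Q^{\ell-2}$ and $\theta=Nc\sum_u(|S_u|-1)$. Our space consists of triples
$$(u,v,w)\in\mathbb F_Q^\kappa\times\mathbb F_Q^\ell\times\mathbb F_Q^\omega .$$
Give each pair $(u,s)$ with $s\in S_u$ its own $N$ labels $w$, and keep one spare label $w_0$. Choose $\omega=O(\log N)$ large enough for this and for $Q^\omega\ge4(\theta+N)$.

Let $\mathcal A$ be the union of the subspaces $\{u=0\}$ and $\{v=0\}$. A quadratic function vanishes on $\mathcal A$ exactly when it has the form $\pi=\langle Mu,v\rangle$. Call $|V\cap E(\pi)|$ the *cost* of $\pi$.

*Low case.* Let $U=\mathcal A$. For each pair $(u,s)$ and each of its labels $w$, put into $V$ all $(u,v,w)$ with $\langle s,v\rangle\ne0$.

The condition $U\subseteq E(\pi)$ forces $\pi=\langle Mu,v\rangle$. A label then costs $0$ if $Mu$ is a nonzero multiple of $s$. It costs $c$ if $Mu$ and $s$ are independent, and $Qc$ if $Mu=0$.

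*High case.* Put $\mathcal A$ into $V$. For each pair $(u,s)$ and each of its labels $w$, also put in all $(u,v,w)$ with $v\ne0$ and $\langle s,v\rangle=0$. Let $U$ contain one point $(u,\mathbf e_i,w_0)$ for each test $u$, where $i$ is the first index with $u_i=1$.

A nonzero quadratic function is nonzero on at least a quarter of its domain. So if $\pi$ does not vanish on $\mathcal A$, its cost is at least $\theta+N$. Otherwise $\pi=\langle Mu,v\rangle$, and $U\subseteq E(\pi)$ forces $Mu\neq0$ for every test. A label costs $0$ if $Mu$ is a multiple of $s$, and $c$ otherwise. The map given by a clique does satisfy $U\subseteq E(\pi)$.

In both cases, a passed test costs exactly $Nc(|S_u|-1)$ and a failed test costs at least $Nc|S_u|$. ∎

### 2.6 Proof of Theorem 1

Assume $\eta\le1/10$. Apply Lemma 8, put $d=r+1$, and let $m$ be the least even integer with $m\ge2d/\eta$. Then $n=N^{O(1)}$.

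Choose a random linear map $\varphi:\mathbb F_Q^d\to\mathbb F$. It is injective with probability $1-o(1)$. Identify $U$ and $V$ with their images under $z\mapsto\varphi(1,z)$.

Let $I$ be the polynomial of degree below $|U|$ that agrees with $X^{\alpha n}$ on $U$. Define the received word by
$$w(x)=\frac{x^{\alpha n}-I(x)}{\Lambda_U(x)}\qquad(x\notin U\cup V),$$
and choose its values on $U\cup V$ independently and uniformly from $\mathbb F$. Set
$$k=k_*-|U|,\qquad\tau=\tau_*-|U|-\theta.$$
Since $a\le n^{1/2+\eta/2}$ and $Q^d\le n^{\eta/2}$, these parameters are as claimed.

The map $g\mapsto f=I+\Lambda_Ug$ is a bijection from the polynomials of degree at most $k$ to those of degree at most $k_*$ with $U\subseteq\operatorname{Agr}(f)$. The agreement of $g$ with $w$ is
$$|\operatorname{Agr}(f)|-|U|-|V\cap\operatorname{Agr}(f)|+\xi(g), \tag{2}$$
where $\xi(g)$ counts its agreements with the random symbols.

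Suppose there is a clique, and take $\pi$ from Lemma 8. Apply Lemma 7 to the homogenization of $\pi+c_*$. With probability $1-o(1)$, some $T\in\mathcal T$ satisfies $T(\varphi(1,z))-c_*=\pi(z)$ for all $z$. Its polynomial $f$ from Lemma 4 has $U\subseteq\operatorname{Agr}(f)$ and makes (2) at least $\tau$.

Suppose there is no clique, but some $g$ has agreement at least $\tau$. Then $|\operatorname{Agr}(f)|\ge\tau_*-2Q^d\ge\alpha n-\Delta$. Lemmas 6 and 8 give
$$|\operatorname{Agr}(f)|\le\tau_*,\qquad|V\cap\operatorname{Agr}(f)|\ge\theta+N.$$
Hence $\xi(g)\ge N$. Lemma 6 leaves at most $Q^{(m+1)^2}$ candidates for $f$, independently of the random symbols. For each candidate,
$$\Pr[\xi(g)\ge N]\le(Q^d/n)^N\le n^{-N/2}.$$
Since $m=O(\log N)$, the union bound is $o(1)$. ∎

### 2.7 Proof of Corollary 2

When $\kappa>\log_2N$, brute force solves Clique in time depending only on $\kappa$. This gives the first assertion.

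The randomized Exponential Time Hypothesis implies that 3-colouring a graph on $\nu$ vertices takes time $2^{\Omega(\nu)}$ [IPZ]. Split the vertices into $\kappa=\lceil\sqrt\nu\rceil$ blocks of size at most $\kappa$. Form a graph on the proper colourings of the blocks, joining compatible colourings of different blocks. Add isolated vertices to reach $N=\kappa3^\kappa$. Theorem 1 gives $n=2^{O(\sqrt\nu)}$, so $n^{c\log n}=2^{O(c\nu)}$. This gives the second assertion.

For a general rate, start from $Q=2$, where $k\sim n/4$ and $\tau\sim n/2$. Pass to an extension field of size at least $2^{Cn}$, with $C$ a large constant. This creates no new solutions, since $\tau>k$.

*To lower the rate*, append $O(n)$ positions carrying random symbols. A set of $\tau\ge k+2$ positions that includes a new one agrees with a codeword with probability at most $2^{-Cn}$. By a union bound, the answer is unchanged with high probability. The relative radius becomes $1-2R+o(1)$.

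*To raise the rate*, append $b=O(n)$ random evaluation points $\gamma_1,\dots,\gamma_b$ carrying the symbol 0. Multiply each old symbol $w(x)$ by $\prod_i(x-\gamma_i)$, and increase $k$ and $\tau$ by $b$. Old solutions give new ones.

Conversely, suppose a new solution disagrees on exactly the set $J$ of new positions. Then $w\prod_{i\in J}(X-\gamma_i)$ agrees with a polynomial of degree at most $k+|J|$ on a set $E$ of at least $\tau+|J|$ old positions. For fixed $E$ and $J$, this is a system of multilinear equations in the $\gamma_i$. By the Schwartz–Zippel lemma and a union bound, with high probability every such system that holds does so identically.

In that case, for each $0\le i\le|J|$, the word $X^iw$ agrees on $E$ with a polynomial $g_i$ of degree at most $k+|J|$. Since $|E|>k+|J|+1$, we have $g_{i+1}=Xg_i$. So $\deg g_0\le k$, and $g_0$ is an old solution. The relative radius becomes $\frac23(1-R)+o(1)$. ∎

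## 3. Constant lists beyond the Johnson radius

We show that a large list near the Johnson radius satisfies a differential equation $f'=P(x,f)/S(x,f)$, and then count the singular points of that equation. The idea that nearby codewords satisfy differential equations comes from [BCPZZ]. The geometric method is modelled on the work of Bogomolov and McQuillan on foliated surfaces. Formulas (4)–(6) below are standard there [B], and their derivations work in every characteristic.

Suppose Theorem 3 fails for $\alpha$. Then there is a sequence of instances, over algebraically closed fields of good characteristic, with degree bound $k=(\alpha^2+o(1))n$, agreements at least $(\alpha-o(1))n$, and list size $L\to\infty$. Agreement sets determine polynomials, so $n\to\infty$. All asymptotics refer to this sequence, and we pass to subsequences freely.

Let $(x_j,y_j)$ be the received points. Let $A_f$ be the agreement set of $f$, and let $a_j$ be the fraction of the list that agrees at position $j$. Then $\sum a_j\ge(\alpha-o(1))n$ and $\sum a_j^2\le k+n/L$. Hence
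$$\sum_j(a_j-\alpha)^2=o(n). \tag{3}$$
The same holds for any sublist whose size tends to infinity.

By (3), the nonnegative numbers $k-|A_f\cap A_g|$, for $f\ne g$, have average $o(n)$. After passing to a random sublist of slowly growing size, we may assume they are all $o(n)$, uniformly.

### 3.1 The differential equation

**Lemma 9.** There are coprime polynomials $S(x,y)\ne0$ and $P(x,y)$, of $y$-degree $O(1)$ and $x$-degree $O(n)$, such that $S(x,f)f'=P(x,f)$ for all but $O(1)$ list members.

*Proof.* Fix $s\ge2$ such that $M=2s+4$ satisfies $M\alpha\beta>5$. For any $M$ list members, consider the determinant with rows
$$(1,\,f,\,\dots,\,f^{s+2},\ \ f',\,ff',\,\dots,\,f^sf').$$
Its degree is at most $k(s+2)^2=kM^2/4$.

Suppose $m_j$ of the rows agree at position $j$. Constant column operations replace $f$ by $f-y_j$, so assume $y_j=0$. For $0\le i\le s$, replace the column $f^{i+1}$ by $f^i\big(f-(x-x_j)f'\big)$. This does not change the determinant. On the agreeing rows, the columns now vanish at $x_j$ to orders at least
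$$0,\,0,\,1,\,2,\,2,\,3,\,3,\,\dots,\,s,\,s,\,s+1,\,s+2,\,s+2,$$
listed in increasing order. The first $m_j$ of these sum to at least $\lfloor m_j^2/4\rfloor-1\ge(m_j^2-5)/4$. So a nonzero determinant would give
$$\sum_jm_j^2\le kM^2+5n.$$
But
$$\sum_jm_j^2=\sum_{f,g}|A_f\cap A_g|\ge\big(M^2\alpha^2+M\alpha\beta-o(1)\big)n,$$
which is larger. So all these determinants vanish.

The matrix with one row for each list member therefore has a nonzero kernel vector. By Cramer's rule, we may take its entries to be polynomials of degree $O(n)$. They are the coefficients of $P$ and $S$, and $S\neq0$ because $L>s+2$. Removing the common factor of $P$ and $S$ loses at most $s+2$ members. ∎

Discard the exceptional members. By coprimality, $S(x,f)\ne0$ for all remaining $f$.

### 3.2 The surface and the vector field

Discard the $o(n)$ received points with $|a_j-\alpha|>\min(\alpha,\beta)/2$.

Polynomials of degree at most $k$ are sections of $\mathcal O(k)$ on $\mathbb P^1$. Compactify this line bundle by a section $C_\infty$, and blow up the remaining received points. Call the resulting smooth surface $\mathcal X$.

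Let $H$ be the pulled-back class of a graph, $F$ the class of a fibre, and $E_j$ the exceptional curves. Then
$$H^2=k,\quad H\cdot F=1,\quad F^2=0,\quad E_j^2=-1,\quad C_\infty=H-kF,$$
$$K_{\mathcal X}=-2H+(k-2)F+\sum_j E_j,\qquad c_2(\mathcal X)=n+o(n).$$
The fibre over $x_j$ has two components, $E_j$ and $E_j'$. They meet at a *node*, where the form $dx$ vanishes.

The strict transforms $C_f$ of the graphs satisfy $C_f\cdot C_g=o(n)$ for $f\ne g$. Their average class is $\Theta=H-\sum a_jE_j$.

Let $D$ be the divisor of poles of the rational vector field $\partial=\partial_x+(P/S)\partial_y$. Since $dx(\partial)=1$, its divisor of zeros is at most twice the fibre at infinity. So $\partial$ is a section of $T_{\mathcal X}(K)$ with finite zero scheme $Z$, where $K=D-cF$ and $0\le c\le2$. The Chern class formula gives
$$\operatorname{len}Z=c_2(\mathcal X)-K_{\mathcal X}\cdot K+K^2. \tag{4}$$

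Call an irreducible curve *invariant* if this section is tangent to it. Each $C_f$ is invariant. On an invariant smooth rational curve $C$, we obtain a nonzero section of $T_C(K)$, so
$$K\cdot C+2=\operatorname{len}(Z\cap C). \tag{5}$$
On a non-invariant curve $\Gamma$, differentiating a local equation gives a nonzero section of $\mathcal O_\Gamma(K+\Gamma)$, so
$$(K+\Gamma)\cdot\Gamma\ge0. \tag{6}$$

Write $D=G+V$, where $V$ collects the components contained in fibres. Put $t=G\cdot F$, which is $O(1)$.

**Lemma 10.** The sum of the multiplicities in $V$ is $o(n)$. Every component $\Gamma$ of $G$ satisfies $\Gamma\cdot\Theta=o(n)$.

*Proof.* By the degree bounds in Lemma 9, $K=tH+uF-\sum e_jE_j$ with $u=O(n)$ and integers $e_j$. By (4),
$$\operatorname{len}Z=O(n)-\sum_j(e_j^2+e_j)\le O(n).$$

Take any $b$ list members. The cokernel of $\mathcal O_{\mathcal X}\to\bigoplus\mathcal O_{C_f}$ has length $\sum_{\{f,g\}}C_f\cdot C_g$. Tensoring with $\mathcal O_Z$ gives
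$$\sum_f\operatorname{len}(Z\cap C_f)\le\operatorname{len}Z+\sum_{\{f,g\}}C_f\cdot C_g\le O(n)+b^2\,o(n).$$
Average over the choice of members, and let $b\to\infty$ slowly. By (5), $D\cdot\Theta=o(n)$.

No $C_f$ is a component of $D$, so every component of $D$ meets $\Theta$ nonnegatively. Every component of a fibre meets $\Theta$ in at least $\min(\alpha,\beta)/2$. Both assertions follow. ∎

A fibre component has intersection number $O(1)$ with $K_{\mathcal X}$, with $C_\infty$, and with each component of $G$. Also $V^2\le0$. So, up to $o(n)$, we may replace $K$ by $G$ in its products with these classes, and $K^2\le G^2+o(n)$.

### 3.3 Numerical constraints

Pass to a subsequence on which the number, multiplicities, degrees and separability of the components of $G$ are constant. Here degree and separability refer to the projection to the $x$-line. Assume also that the joint distribution of the bounded integers $\Gamma\cdot E_j$, for uniformly random $j$, converges. Write $\mathbb E$ for the limiting expectation.

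For an effective divisor $\Gamma\le G$, put
$$t_\Gamma=\Gamma\cdot F,\qquad z_\Gamma=\Gamma\cdot E_j-t_\Gamma\alpha.$$
Write $\Gamma=t_\Gamma H+u_\Gamma F-\sum(\Gamma\cdot E_j)E_j$. Lemma 10 and (3) give $u_\Gamma/n\to\alpha\,\mathbb Ez_\Gamma$. Substituting,
$$\frac{\Gamma\cdot\Gamma'}n\to-\mathbb E z_\Gamma z_{\Gamma'},\qquad\frac{K_{\mathcal X}\cdot\Gamma}n\to t_\Gamma\alpha\beta+(1-2\alpha)\mathbb Ez_\Gamma,\qquad\frac{\Gamma\cdot C_\infty}n\to\alpha\,\mathbb Ez_\Gamma. \tag{7}$$

Put $i=G\cdot E_j$ and $z=z_G=i-t\alpha$. Since $dx(\partial)=1$ while $dx$ vanishes at the nodes, every node lies on $D$. All but $o(n)$ of them lie on $G$. At such a node $G$ meets both $E_j$ and $E_j'$, so $1\le i\le t-1$ almost surely.

By (4) and (7),
$$0\le\frac{\operatorname{len}Z}n\le\mathbb E\mu+o(1), \tag{8}$$
where
$$\mu=1-t\alpha\beta-(1-2\alpha)z-z^2=1-\frac{i(t-i)}t-\Big(1+\frac1t\Big)z^2.$$

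Along a component $\Gamma$ of $G$, the section $\partial$ of $T_{\mathcal X}(K)$ is annihilated by $dx$. If $\Gamma$ is separable, then $dx$ does not annihilate its general tangent line, so $\Gamma$ is not invariant. By (6) and (7),
$$\mathbb Ez_\Gamma^2+\mathbb Ezz_\Gamma\le0\qquad\text{for every separable component }\Gamma. \tag{9}$$

**Lemma 11.** If all components of $G$ are separable, then $\alpha=1/2$.

*Proof.* Sum (9) with the multiplicities $e_\Gamma$ of the components. This gives $\sum e_\Gamma\mathbb Ez_\Gamma^2+\mathbb Ez^2\le0$. So all $z_\Gamma$ vanish almost surely, and $i=t\alpha$ is an integer. Then (8) gives $t\alpha\beta\le1$.

Let $G_0$ be the reduced curve underlying $G$. The form $dx$ induces a section of $\omega_{G_0}(2F)$. By separability it is nonzero on each component, and it vanishes at $n-o(n)$ nodes. Adjunction and (7) give
$$n-o(n)\le(K_{\mathcal X}+G_0+2F)\cdot G_0=t_{G_0}\alpha\beta n+o(n).$$
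Since $t_{G_0}\le t$, we get $t\alpha\beta=1$. This says $i(t-i)=t$, or $(i-1)(t-i-1)=1$. Hence $i=2$ and $t=4$. ∎

### 3.4 Proof of Theorem 3

We may assume that all instances satisfy (a), or that all satisfy (b).

**Case (a).** By (8), some integer $1\le i\le t-1$ has $\mu\ge0$.

If $2\le i\le t-2$, then $i(t-i)\ge t$, with equality only for $(i,t)=(2,4)$. We would then also need $z=0$, which gives the excluded value $\alpha=1/2$.

So $i\in\{1,t-1\}$ and $z^2\le1/(t+1)$. Therefore
$$\min(\alpha,\beta)\le\frac{1+(t+1)^{-1/2}}t.$$
The right side decreases in $t$, so (a) gives $p=0$ or $t<p$. All components of $G$ are then separable, contradicting Lemma 11.

**Case (b).** We first show that $C_\infty$ is invariant. Otherwise (6) and (7) give $\mathbb Ez\ge\alpha>5/8$. But (8) and $i(t-i)\ge t-1$ give
$$\mathbb Ez^2\le\frac1{t+1}\le\frac13<\Big(\frac58\Big)^2.$$
So $C_\infty$ is invariant, and (5), (7) and (8) yield
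$$0\le\alpha\,\mathbb Ez\le\mathbb E\mu. \tag{10}$$

Put $\ell=t-i\ge1$, so that $z=t\beta-\ell$. Expanding,
$$\mu-\alpha z=1-(z^2+z+\ell\alpha).$$
For $\ell\ge2$ this is negative, because $z^2+z\ge-1/4$ and $2\alpha>5/4$. By (10), it must be nonnegative for $\ell=1$. With $\zeta=t\beta-1\ge\mathbb Ez\ge0$, this says
$$\zeta(1+\zeta)\le\beta=(1+\zeta)/t.$$
Hence $\zeta<\beta$ and $0\le\zeta\le1/t$. The latter means $1/t\le\beta\le1/t+1/t^2$.

By (b), $t$ is not a multiple of $p$. Inseparable components have degree divisible by $p$, so some component $\Gamma$ is separable. It is not invariant, so $\Gamma\neq C_\infty$, and (7) gives $\mathbb Ez_\Gamma\ge0$.

Put $\ell_\Gamma=\Gamma\cdot E_j'=t_\Gamma\beta-z_\Gamma$ and $\lambda=\mathbb E\ell_\Gamma\le t_\Gamma\beta$. Both $z$ and $z_\Gamma$ have nonnegative mean, and $(\ell-1)\ell_\Gamma\ge0$. So (9) gives
$$\mathbb Ez_\Gamma^2\le-\mathbb Ezz_\Gamma\le-\operatorname{Cov}(\ell,\ell_\Gamma)\le(\mathbb E\ell-1)\lambda\le\zeta\lambda.$$

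If $\lambda=0$, then $z_\Gamma=t_\Gamma\beta\neq0$ almost surely, which contradicts this inequality. So $\lambda>0$. Since $\ell_\Gamma$ is an integer,
$$\mathbb Ez_\Gamma^2\ge\operatorname{Var}\ell_\Gamma\ge\lambda(1-\lambda).$$
It follows that $t_\Gamma\beta\ge\lambda\ge1-\zeta$, and so
$$(t-t_\Gamma)\beta\le2\zeta<2\beta.$$
Thus any other component of $G$ has degree 1 and is separable. Lemma 11 gives $\alpha=1/2$, contradicting $\alpha>5/8$. ∎
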